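\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NE}{\overline{NE}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The cone theorem for distributions and tensor fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cone theorem for log canonical distributions of any rank $r$ on normal complex projective varieties, with no integrability assumption and with the optimal bound $r+1$ on the lengths of extremal rays. This is a special case of a cone theorem for arbitrary contravariant tensor fields.
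\end{abstract}

\maketitle

\section{Introduction}

The cone theorem \cite{Mor82,KM98,Fuj11} has been extended from the canonical class of a variety to that of several kinds of foliation. It holds in rank one \cite{BM16,CS25}, in corank one on threefolds \cite{Spi20,CS21}, and for algebraically integrable foliations \cite{ACSS,CHLX}. Most recently it was proved for corank one foliations with local first integrals \cite{CS26b}. In general, Cascini and Spicer ask whether the existence of a $K_{\mathcal F}$-negative curve forces the existence of a $K_{\mathcal F}$-negative rational curve \cite[Introduction, Question (1)]{CS26a}.

The canonical class and the notion of log canonicity make sense for every \emph{distribution}, that is, every saturated subsheaf of $T_X$. However, the arguments above rely on leaves, invariant divisors or first integrals, and we know of no earlier cone theorem for non-integrable distributions. We show here that the cone theorem requires neither integrability nor even a subsheaf of $T_X$.

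A \emph{tensor field of type} $(r_1,\dots,r_a)$ is a nonzero rational section $\theta$ of $\bigwedge^{r_1}T_X\otimes\dots\otimes\bigwedge^{r_a}T_X$. Its canonical divisor $K_\theta$ is its divisor of poles minus its divisor of zeros. Log discrepancies are measured in logarithmic tangent bundles, see Definition~\ref{def:lc}. We write $\NE(X)_{-\infty}$ for the closed cone generated by the curves in the non-log-canonical locus, which is zero in the log canonical case.

\begin{theorem}\label{thm:main}
Let $X$ be a normal complex projective variety, let $\theta$ be a tensor field of type $(r_1,\dots,r_a)$ on $X$, and let $\Delta\geq0$ be a $\mathbb Q$-divisor such that $K_\theta+\Delta$ is $\mathbb Q$-Cartier. Put $\ell=\sum_i(r_i+1)$. Then the $(K_\theta+\Delta)$-negative extremal rays of $\NE(X)$ which are not contained in $\NE(X)_{-\infty}$ form a countable set $\{R_j\}$, and the following hold.
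\begin{enumerate}
\item We have
\[
\NE(X)=\NE(X)_{K_\theta+\Delta\geq0}+\NE(X)_{-\infty}+\sum_jR_j.
\]
\item If $A$ is an ample $\mathbb Q$-divisor, then $K_\theta+\Delta+A$ is negative on only finitely many $R_j$. In particular, the $R_j$ are discrete in the half-space $K_\theta+\Delta<0$.
\item Each $R_j$ contains the class of a rational curve $C_j$ with
\[
-\ell\leq(K_\theta+\Delta)\cdot C_j<0.
\]
\end{enumerate}
\end{theorem}

Nothing is assumed about the singularities of $X$ beyond normality. The theorem applies to Pfaff fields, Poisson structures and webs. By taking tensor products, it also applies to the adjoint classes $tK_{\mathcal D}+(1-t)K_X$ of a distribution $\mathcal D$, for rational $t\in[0,1]$. Our main application is the following.

\begin{corollary}\label{cor:dist}
Let $\mathcal D$ be a distribution of rank $r\geq1$ on a normal complex projective variety $X$, and let $\Delta\geq 0$ be a $\mathbb Q$-divisor such that $(\mathcal D,\Delta)$ is log canonical. Then
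\[
\NE(X)=\NE(X)_{K_{\mathcal D}+\Delta\geq0}+\sum_j\mathbb R_{\geq0}[C_j]
\]
for countably many rational curves $C_j$ with $0<-(K_{\mathcal D}+\Delta)\cdot C_j\leq r+1$. In particular, $K_{\mathcal D}+\Delta+(r+1)H$ is nef for every ample Cartier divisor $H$.
\end{corollary}

On a projective manifold which is not uniruled, every torsion-free quotient of a tensor power of $\Omega^1_X$ has pseudo-effective determinant, by Campana and P\u{a}un \cite{CP19}. We obtain the corresponding statement for nefness.

\begin{corollary}\label{cor:quot}
Let $X$ be a complex projective manifold and let $\mathcal Q$ be a locally free quotient of $(\Omega^1_X)^{\otimes m}$. Then $\det\mathcal Q$ is nef if and only if it has nonnegative degree on every rational curve. In particular, it is nef if $X$ contains no rational curves.
\end{corollary}

\subsection{Outline of the proof}
Put $L=K_\theta+\Delta$, and let $R$ be an $L$-negative ray with a nef supporting class $N$. If $N$ is not big, then $R$ is a limit of complete intersection curves. The tensor field forces $T_X$ to have positive slopes on these curves, and foliated bend-and-break gives a rational curve in $R$. If $N$ is big, we pass to a component $V$ of its null locus, as in \cite{Kee99,CTX15,BM16}. The usual next step is adjunction, but $\theta$ need not induce any tensor field on $V$. We prove directly that $-L\cdot C$ is nevertheless bounded by the slopes of $T_V$ along suitable curves $C\subset V$.

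For this we modify $C\times X$ in finitely many fibres, at a cost given by those slopes, until the graph $\Gamma$ of $C$ can be contracted to a point. It then suffices to prove a semipositivity theorem: a fibrewise log canonical tensor field has nonnegative degree on a contractible section. If the degree were negative, a power of the tensor field would be very small on the fibres over the boundary of a large domain in $C$. We solve a Monge--Amp\`ere equation over this domain and use the Bochner formula to carry the smallness to the interior fibres, where it contradicts log canonicity.

The use of the graph goes back to \cite{Miy87,BM16}. The Bochner argument with prescribed Ricci curvature is due to Enoki \cite{Eno88}. Its use on a domain with boundary is modelled on the convexity of the Mabuchi functional \cite{BB17}, particularly the approach by $\varepsilon$-geodesics in \cite{CLP16}, and on the curvature computation of \cite{BB79}.

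\begin{remark}
The bound $\ell$ is attained by the tensor powers of $\partial_1\wedge\dots\wedge\partial_r$ on $\mathbb P^r\times Y$. The preprint \cite{LSJ}, which builds on \cite{JLR}, is needed only for this sharp constant. Using the bound of \cite{BM16} in its place gives Theorem~\ref{thm:main} with $2\sum r_i$ instead of $\ell$. We make no assertion that the curves $C_j$ are tangent to $\mathcal D$, or that the rays $R_j$ can be contracted.
\end{remark}

\section{Preliminaries}

We work over $\mathbb C$, follow the terminology of \cite{KM98}, and write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\subsection{Tensor fields}
A tensor field $\theta$ of type $(r_1,\dots,r_a)$, where $a\geq1$ and $r_i\geq1$, has \emph{order} $m=\sum r_i$. We regard it as a rational section of $T_X^{\otimes m}$, or as a multilinear form on rational $1$-forms. Let $E$ be a prime divisor on a normal birational model $Y$ of $X$. At the generic point of $E$, let $\pol_E\theta\in\mathbb Z$ and $\pol^{\log}_E\theta\in\mathbb Z$ be the pole orders of $\theta$ as a section of $T_Y^{\otimes m}$ and of $T_Y(-\log E)^{\otimes m}$. Both are additive under tensor products. By definition $K_\theta=\sum_{E\subset X}(\pol_E\theta)E$.

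\begin{definition}\label{def:lc}
Suppose that $\Delta\geq0$ and that $K_\theta+\Delta$ is $\mathbb Q$-Cartier. The \emph{log discrepancy} of a prime divisor $E$ over $X$ is
\[
\ld(E)=\pol_E^{\log}\theta-\ord_E(K_\theta+\Delta).
\]
We let $\Nlc\subset X$ be the Zariski closure of the union of the centres of all $E$ with $\ld(E)<0$. The pair $(\theta,\Delta)$ is \emph{log canonical} if $\Nlc=\emptyset$.
\end{definition}

If $\theta$ is a rational section of $\det\mathcal D$ for a distribution $\mathcal D$, then $K_\theta=K_{\mathcal D}$. In this case $\epsilon(E)=\pol^{\log}_E\theta-\pol_E\theta$ equals $0$ if $\mathcal D$ is tangent to $E$, and $1$ otherwise. So log canonicity is the familiar requirement that all discrepancies are at least $-\epsilon(E)$. It is the usual notion for foliations, and for pairs when $\mathcal D=T_X$.

A tensor field $\Xi$ on a normal variety is \emph{regular with values in} a Cartier divisor $D$ if $K_\Xi\leq D$, and \emph{regular} if $K_\Xi\leq0$. By normality, the values of a regular tensor field on differentials of regular functions are regular functions. A semipositive $(1,1)$-form $\omega$ defines a seminorm $|\Xi|_\omega$ at smooth points. This seminorm increases with $\omega$ and is multiplicative under tensor products.

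Replacing $(\theta,\Delta)$ by $(\theta^{\otimes j},j\Delta)$ multiplies $K_\theta+\Delta$, $\ell$ and all log discrepancies by $j$. We may therefore adopt the following convention.

\smallskip
\emph{From now on $(X,\theta,\Delta)$ is as in Theorem~\ref{thm:main}, $n=\dim X$, the order of $\theta$ is $m$, and $L=K_\theta+\Delta$ is Cartier.}
\smallskip

If $s_L$ is a local equation of $L$, then $s_L\theta$ is regular and $\ld(E)=\pol_E^{\log}(s_L\theta)$.

\subsection{Algebraic inputs}
An irreducible curve $\Gamma$ on a normal projective variety $\cX$ is \emph{contractible} if there is a birational morphism from $\cX$ to a normal proper algebraic space which maps $\Gamma$ to a point and is an isomorphism elsewhere.

\begin{theorem}\label{thm:grauert}
Let $\mathfrak a\subset\cO_{\cX}$ be an ideal with cosupport $\Gamma$, and let $E$ be the Cartier divisor which it defines on its normalized blow-up. If $-E|_E$ is ample, then $\Gamma$ is contractible.
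\end{theorem}

\begin{proof}
By Grauert's criterion \cite[\S3]{Gra62}, the connected divisor $E$ contracts to a point of a normal compact complex space. The contraction factors through $\cX$, since $\cX$ is normal. Its target is Moishezon, so it is a morphism of algebraic spaces by \cite[\S7]{Art70}.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.4]{Bir17}, \cite[\S1]{ELMNP}}]\label{thm:null}
Let $N$ be a nef and big $\mathbb R$-Cartier divisor on a projective variety. The union of the subvarieties $Z$ of positive dimension with $N^{\dim Z}\cdot Z=0$ is the proper closed subset $\mathbf B_+(N)$. It equals the stable base locus of $N-A'$ for every sufficiently small ample $A'$ such that $N-A'$ is $\mathbb Q$-Cartier.
\end{theorem}

Let $V$ be a normal projective variety with an ample divisor $H$. A \emph{general complete intersection curve} $C\subset V$ is one cut out by general members of sufficiently large multiples of $H$, with $C=V$ if $V$ is a curve. It lies in the smooth locus of $V$, and the Harder--Narasimhan filtration of $T_V$ restricts to that of $T_V|_C$ \cite{Fle84}.

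\begin{theorem}[{\cite[Theorem 1.1]{LSJ}}]\label{thm:bb}
Let $C\subset V$ be a general complete intersection curve, let $\mathcal F$ be a foliation of rank $r$ on $V$ with $K_{\mathcal F}\cdot C<0$, and let $D$ be an ample divisor. Then $V$ contains a rational curve $\Sigma$ with
\[
D\cdot\Sigma\leq(r+1)\frac{D\cdot C}{-K_{\mathcal F}\cdot C}.
\]
\end{theorem}

\subsection{Analytic inputs}

\begin{theorem}[{\cite[Theorem 1.1]{GL10}}]\label{thm:dirichlet}
Let $(M,\alpha)$ be a compact K\"ahler manifold of dimension $d$, each component of which has nonempty smooth boundary. Let $\mu\leq\alpha^d$ be a smooth positive volume form. Then there is a function $u$, smooth up to the boundary, with $\alpha+dd^cu>0$, $(\alpha+dd^cu)^d=\mu$ and $u|_{\partial M}=0$.
\end{theorem}

\begin{theorem}[\cite{Ber19,Tos18}]\label{thm:envelope}
Let $(Y,\alpha)$ be a compact K\"ahler manifold of dimension $n$ without boundary, let $\xi$ be a smooth function, and let $\xi^*$ be the largest $\alpha$-plurisubharmonic function below $\xi$. Then $\xi^*$ is continuous, $\alpha+dd^c\xi\geq0$ on $\{\xi^*=\xi\}$, and
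\[
(\alpha+dd^c\xi^*)^n=\mathbf 1_{\{\xi^*=\xi\}}(\alpha+dd^c\xi)^n.
\]
\end{theorem}

\section{Semipositivity along contractible sections}

We begin with three lemmas. The first turns log canonicity into a lower bound for a norm. It is important that the function $g$ in it does not depend on $k$.

\begin{lemma}\label{lem:test}
Let $X^\circ$ be a normal affine variety of dimension $n$, and let $U\subset X^\circ$ be open and relatively compact. Let $\vartheta$ be a regular tensor field of order $m$ with $\pol_E^{\log}\vartheta\geq0$ for every $E$ over $X^\circ$, and let $J$ be a regular tensor field of type $(n)$. Then there are nonzero regular functions $g,g_1,g_2,\dots$, with each $g_k$ vanishing on $\operatorname{Sing}X^\circ$, which have the following property. For all $k\geq1$ and $\eta>0$ there are a constant $c>0$ and a continuous function $\psi$ on $X^\circ$, smooth and plurisubharmonic on $\{g_k\neq0\}$, such that
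\[
|\vartheta^{\otimes k}\otimes J^{\otimes m}|_{dd^c\psi}\geq c\,|g|\,|g_k|^\eta\qquad\text{on }U\cap\{g_k\neq0\}.
\]
\end{lemma}

\begin{proof}
Let $\Phi_0$ be a finite set of nonzero regular functions which generates the coordinate ring and contains a function vanishing on $\operatorname{Sing}X^\circ$. For a finite set $\Phi\supset\Phi_0$ of nonzero regular functions, let $|\cdot|_\Phi$ be the norm defined by
\[
\omega_\Phi=\sum_{f\in\Phi}\tfrac{i}{2\pi}\,d\log f\wedge\overline{d\log f}
\]
where no member of $\Phi$ vanishes. Let $\mathfrak t_\Phi$ and $\mathfrak j_\Phi$ be the fractional ideals generated by the values of $\vartheta$ and of $J$ on the forms $d\log f$, $f\in\Phi$. Up to constant factors, $|\vartheta|_\Phi^2$ and $|J|_\Phi^2$ are the sums of the squared moduli of these generators.

We claim that for each $\Phi$ there are $\Phi'\supset\Phi$ and $c>0$ with
\begin{equation}\label{eq:step}
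|\vartheta|_\Phi\,|J|_{\Phi'}^m\geq c\,|J|_\Phi^m
\end{equation}
wherever the terms are defined on $U$. Take a projective resolution $Y\to X^\circ$ on which $\mathfrak t_\Phi$ and $\mathfrak j_\Phi$ become invertible, with a simple normal crossing divisor $D$ supporting their divisors and the divisor of $J$. Locally, $\Omega^1_Y(\log D)$ is generated by logarithmic differentials of rational functions. So we can choose $\Phi'\supset\Phi$ such that the $\cO_Y$-span of the forms $d\log f$, $f\in\Phi'$, contains $\Omega^1_Y(\log D)$. Then $\mathfrak j_{\Phi'}\cO_Y$ contains the invertible fractional ideal $\mathfrak j_D=J(\Omega^n_Y(\log D))$.

Let $E$ be a component of $D$, with local equation $t$. Let $\Lambda$ be the stalk of $\Omega_Y^1(\log D)$ at the generic point of $E$, and let $\Lambda_\Phi\subset\Lambda$ be spanned by the forms $d\log f$, $f\in\Phi$. The length of $\Lambda/\Lambda_\Phi$ is $e=\ord_E\mathfrak j_\Phi-\ord_E\mathfrak j_D$, so $t^e\Lambda\subset\Lambda_\Phi$. It follows that
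\[
\ord_E\mathfrak t_\Phi\leq me-\pol_E^{\log}\vartheta\leq me.
\]
Hence $\mathfrak j_\Phi^m\cO_Y\subset\mathfrak t_\Phi\mathfrak j_D^m\subset\mathfrak t_\Phi\mathfrak j_{\Phi'}^m\cO_Y$. Since the preimage of $\overline U$ in $Y$ is compact, this gives \eqref{eq:step}.

Apply the claim repeatedly to obtain $\Phi_0\subset\Phi_1\subset\cdots$. Since $|\vartheta|_\Phi$ increases with $\Phi$, we get
\[
|\vartheta|^k_{\Phi_k}|J|^m_{\Phi_k}\geq c_k|J|^m_{\Phi_0}\geq c_k'|g|
\]
on $U$, where $g$ is a fixed nonzero regular function in $\mathfrak j_{\Phi_0}^m$. Put $g_k=\prod_{f\in\Phi_k}f$, $\eta'=\eta/(km+nm)$ and $\psi=\sum_{f\in\Phi_k}|f|^{2\eta'}$. Then
\[
dd^c\psi=\eta'^2\sum_{f\in\Phi_k}|f|^{2\eta'}\tfrac{i}{2\pi}\,d\log f\wedge\overline{d\log f}\geq c''|g_k|^{2\eta'}\omega_{\Phi_k}
\]
on $U\cap\{g_k\neq0\}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:contact}
Let $(Y,\alpha)$ be a compact K\"ahler manifold of dimension $n$ without boundary. Let $\xi$ be a smooth function on an open subset of $Y$, and let $T\in\mathbb R$ be such that $\{\xi\leq T+1\}$ is compact. Put $S=\{\xi<T,\ \alpha+dd^c\xi\geq0\}$. Then
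\[
\int_S(\alpha+dd^c\xi)^n\geq\int_{\{\xi<T\}}\alpha^n.
\]
\end{lemma}

\begin{proof}
Compose $\xi$ with a smooth nondecreasing function which is the identity on $(-\infty,T]$ and is constant on $[T+1,\infty)$, and extend by this constant. We may thus assume that $\xi$ is smooth on $Y$. Theorem~\ref{thm:envelope} and the comparison principle, applied to $\xi^*$ and the constant $T$, give
\[
\int_S(\alpha+dd^c\xi)^n\geq\int_{\{\xi^*<T\}}(\alpha+dd^c\xi^*)^n\geq\int_{\{\xi^*<T\}}\alpha^n\geq\int_{\{\xi<T\}}\alpha^n.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:metric}
Let $(M,\alpha)$ be as in Theorem~\ref{thm:dirichlet}, and fix integers $m',b'\geq1$. There are smooth functions $u$ and $w\geq-1$, both zero on $\partial M$, such that $\omega=\alpha+dd^cu$ is K\"ahler and the following hold.
\begin{enumerate}
\item Let $v\colon M\to[-\infty,\infty)$ be continuous, with $v\leq0$ on $\partial M$. If $v$ is smooth and satisfies $\alpha+dd^cv\geq0$ where it is finite, then $u\geq v/2$. In particular $u\geq0$.
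\item If $\Xi$ is a nowhere zero holomorphic section of $T_M^{\otimes m'}$ on an open set, then
\[
\tr_\omega dd^c\bigl(\log|\Xi|^2_\omega+w\bigr)\geq b'd.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\beta>0$ with $\Ric\alpha\leq\beta\alpha$. Let $h$ solve $\tr_\alpha dd^ch=-d$ with $h|_{\partial M}=0$, and choose $\lambda\in(0,1)$ with $(m'\beta+1)\lambda\max h\leq1$. For small $\varepsilon>0$, Theorem~\ref{thm:dirichlet} gives K\"ahler forms $\omega'=\alpha+dd^cu'$ and $\omega=\alpha+dd^cu$, with $u'=u=0$ on $\partial M$, such that
\[
\omega'^d=\lambda^d\alpha^d,\qquad\omega^d=\varepsilon e^{-\beta u'}\alpha^d<2^{-d}\alpha^d.
\]
At an interior maximum of $v/2-u$ we would have $\omega\geq\alpha/2$, which is impossible. This proves (1). Similarly, at an interior maximum of $(1-\lambda)u-u'$ we would have $\omega'>\lambda\alpha$, so $(1-\lambda)u\leq u'$. The maximum principle also gives $u\leq h$. Therefore
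\[
w:=(m'\beta+1)(u'-u)\geq-1.
\]

We have $\Ric\omega=\Ric\alpha+\beta\,dd^cu'\leq\beta\omega'$. Hence each eigenvalue of $\Ric\omega$ with respect to $\omega$ is at most $\beta\tr_\omega\omega'$. The mean curvature of $(T_M,\omega)$ is the Ricci endomorphism, so the Bochner inequality gives
\[
\tr_\omega dd^c\log|\Xi|_\omega^2\geq-m'\beta\tr_\omega\omega'.
\]
Thus the left side of (2) is at least $\tr_\omega\omega'-(m'\beta+1)d$. Finally, $\tr_\omega\omega'\geq d(\omega'^d/\omega^d)^{1/d}$ tends uniformly to infinity as $\varepsilon\to0$. This gives (2).
\end{proof}

We can now prove the semipositivity theorem. For a curve $C$, we regard $\theta$ as a tensor field on $C\times X$, and on its birational models, which is tangent to the fibres over $C$.

\begin{proposition}\label{prop:semipos}
Let $\gamma\colon C\to X$ be a morphism from a smooth projective curve with $\gamma(C)\not\subset\Nlc$. Let $(f,q)\colon\cX\to C\times X$ be a projective birational morphism from a normal variety which is an isomorphism over all but finitely many points of $C$. Let $\Gamma\subset\cX$ be the strict transform of the graph of $\gamma$. Let $Q$ be a divisor on $C$ such that, near $\Gamma$, the tensor field $\theta$ is regular with values in $\cL=q^*L+f^*Q$. If $\Gamma$ is contractible, then $\cL\cdot\Gamma\geq0$.
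\end{proposition}

\begin{proof}
Suppose that $\cL\cdot\Gamma<0$. We omit pullbacks from the notation.

\smallskip
\emph{Step 1: a projective model.}
Let $\cX\to\mathcal Z$ contract $\Gamma$. Choose a connected affine \'etale neighbourhood $Z^\circ\to\mathcal Z$ of the image point in which this point has a single preimage. Embed $Z^\circ$ as a closed subvariety of an affine space $\mathbb A\subset\mathbb P$, with that preimage at the origin. Put $W^\circ=\cX\times_{\mathcal Z}Z^\circ$. This is a normal closed subvariety of $\cX\times\mathbb A$, it is \'etale over $\cX$, and it contains $\Gamma$. The projection $p\colon W^\circ\to Z^\circ$ contracts $\Gamma$ and is an isomorphism elsewhere. Hence $-\cL$ is ample on $W^\circ$. We choose $Z^\circ$ small enough that $\theta$ is regular with values in $\cL$ on $W^\circ$.

Let $W$ be the normalization of the closure of $W^\circ$ in $\cX\times\mathbb P$. Then $W\setminus W^\circ$ is the preimage of the hyperplane at infinity $H_\infty$. Let $Y\to W$ be a projective resolution which is an isomorphism over the smooth locus, and write $Y_t$ for the fibre of $f\colon Y\to C$ over $t$. Put
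\[
\rho=\log(1+\|p\|^2),\qquad\omega_0=p^*\omega_{\mathrm{FS}},\qquad\omega_s=\omega_0+s\,\omega_Y\quad(0<s\leq1),
\]
where $\omega_Y$ is a K\"ahler form on $Y$. Over $W^\circ$ we have $\omega_0=dd^c\rho$, and $\rho=0$ over $\Gamma$.

\smallskip
\emph{Step 2: curves near $\Gamma$.}
Choose an irreducible curve $\Gamma'\subset Y$ mapping onto $\Gamma$, and rational functions $y=(y_1,\dots,y_n)$ which generate its ideal at its generic point. The map $(f,y)$ to $C\times\mathbb C^n$ is defined and \'etale on a Zariski open set $Y'$ containing all but finitely many points of $\Gamma'$. Choose a nonconstant rational function $z$ on $C$ with a pole at each point of $f(\Gamma'\setminus Y')$. For large $R$ put
\[
M=\{|z\circ f|\leq R\}\subset Y,\qquad\Gamma'_R=\Gamma'\cap M.
\]
Then $M$ has smooth boundary, which is a union of smooth fibres of $f$.

By the \L ojasiewicz inequality, the distance from $\Gamma_R'$ to $Y\setminus Y'$ is at least a fixed negative power of $R$. On balls of half this radius centred on $\Gamma'_R$, the first two derivatives of $(f,y)$ and the inverse of its differential are bounded by a fixed power of $R$. The inverse function theorem therefore gives local inverses of $(f,y)$ whose radius is a fixed negative power of $R$, and these glue along $\Gamma'_R$ by uniqueness. So there is $\kappa>0$ such that for all large $R$ we have a holomorphic family of maps
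\begin{equation}\label{eq:tube}
h_c\colon\Gamma'_R\to M\cap\{\rho<1\},\qquad f\circ h_c=f,\quad y\circ h_c=c\qquad(|c|\leq R^{-\kappa}),
\end{equation}
where $h_0$ is the inclusion.

\smallskip
\emph{Step 3: a tensor field which is small on $\partial M$.}
Fix a general point $t_0\in C$, let $x_0\in\Gamma$ lie over $t_0$, and let $x_0'\in\Gamma'$ lie over $x_0$. Choose an affine neighbourhood $X^\circ$ of $\gamma(t_0)$ which is disjoint from $\Nlc$ and on which $L$ has an equation $s_L$. Put $\vartheta=s_L\theta$, and fix a regular tensor field $J$ of type $(n)$ on $X^\circ$.

The map $W^\circ\to C\times X$ is a local isomorphism at $x_0$. We may thus identify a compact neighbourhood of $x_0$ with $\overline{\mathbb D}\times\overline U$, where $U\Subset X^\circ$ is open and $\mathbb D$ is a disc around $t_0$. We take $\mathbb D$ so small that $\gamma(\overline{\mathbb D})\subset U$, that $z$ has no pole on $\overline{\mathbb D}$, and that $Y$ is smooth over $\mathbb D$. Let $g,g_1,g_2,\dots$ be given by Lemma~\ref{lem:test}, scaled to have modulus at most $1$ on $U$.

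Let $F$ be the pullback to $W^\circ$ of the polar divisor of $z$. Let $\mathcal J\subset\cO_{W^\circ}$ be the ideal of functions $\phi$ such that $\phi J$ has no poles; it is trivial at $x_0$. Since $-\cL$ is ample, for some $j\geq1$ there are sections $\sigma$ of $\cO(-j\cL-F)$ and $\sigma'$ of $\mathcal J\otimes\cO(-j\cL)$ which generate these sheaves at $x_0$. Put
\[
\Theta=\sigma\,\theta^{\otimes j},\qquad J'=\sigma'\,\theta^{\otimes j}\otimes J.
\]
Then $\Theta$, $z\Theta$ and $J'$ are regular on $W^\circ$. Since $Z^\circ$ is affine, there are also finitely many sections $\phi_i$ of $\cO_{W^\circ}(-F)$ which generate it outside $\Gamma$. Choose $b\geq1$ such that the poles on $W$ of $\Theta$, $z\Theta$, $J'$, $\phi_i$ and $z\phi_i$ are all bounded by $bH_\infty$.

Let $\nu$ be the vanishing order of $g|_{Y_{t_0}}$ at $x_0'$. Put $\kappa'=2\kappa\nu+1$, and fix $k$ such that
\begin{equation}\label{eq:k}
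2k-\kappa'-\tfrac12(k+m)\geq1.
\end{equation}
Define
\[
\Xi=\Theta^{\otimes k}\otimes J'^{\otimes m},\qquad b'=(k+m)b,
\]
and let $m'$ be the order of $\Xi$. Both $\Xi$ and $z^k\Xi$ are regular on $W$ with values in $b'H_\infty$. Consequently the polar divisor $P$ of $\Xi$, as a section of $T_Y^{\otimes m'}(b'H_\infty)$, is exceptional over $W$. Moreover, $\omega_0$ is pulled back from $\mathbb P$, so locally on $W$ it is bounded above by a finite sum of forms $i\,d\phi\wedge\overline{d\phi}$ with $\phi$ regular. Hence there is a constant $c_0$ such that
\begin{equation}\label{eq:small}
\log|z^k\Xi|^2_{\omega_0}-b'\rho\leq c_0
\end{equation}
on the smooth locus of $W^\circ$.

Near $x_0$, the tensor field $\Xi$ is a unit times $\vartheta^{\otimes j(k+m)}\otimes J^{\otimes m}$, up to the order of the factors. After shrinking $U$ and $\mathbb D$, this holds on $\overline{\mathbb D}\times\overline U$. Put $g'=g_{j(k+m)}$, let $\nu'$ be the vanishing order of $g'|_{Y_{t_0}}$ at $x_0'$, and choose $\eta>0$ with $2\kappa\nu'\eta\leq1$. On $U^*=U\cap\{gg'\neq0\}$ consider the pluriharmonic function
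\[
G=-\log|g|^2-\eta\log|g'|^2\geq0.
\]
Note that $\mathbb D\times U^*$ is smooth, so it is an open subset of $Y$. Lemma~\ref{lem:test} provides a continuous function $\psi$ on $\overline U$, smooth and plurisubharmonic on $U^*$, such that
\begin{equation}\label{eq:test}
\log|\Xi|^2_{dd^c\psi}\geq-G-O(1)\qquad\text{on }\mathbb D\times U^*.
\end{equation}
Here and below, $O(1)$ is bounded independently of $R$ and $s$. All choices other than $R$ and $s$ are now fixed.

\smallskip
\emph{Step 4: the metrics.}
Apply Lemma~\ref{lem:metric} to $(M,\omega_s)$, with $d=n+1$, to obtain $u$, $w$ and $\omega=\omega_s+dd^cu$. Put
\[
\varphi=\log|\Xi|^2_\omega+w-b'(\rho+u)+2k\log R-c_0.
\]
The function $|\Xi|_\omega^2e^{-b'\rho}$ is the squared norm of $\Xi$ as a section of $T_Y^{\otimes m'}(b'H_\infty)$. Thus $\varphi$ is smooth outside $P$ and the zeros of this section. Since $\omega_0+dd^cu\leq\omega$, Lemma~\ref{lem:metric}(2) gives
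\begin{equation}\label{eq:subh}
dd^c\varphi\wedge\omega^n\geq0
\end{equation}
wherever $\varphi$ is smooth. Fix a smooth convex function $\chi$ on $\mathbb R$ which is zero on $(-\infty,0]$, is positive on $(0,\infty)$, and satisfies $0\leq\chi'\leq1$. We will obtain contradictory estimates for
\[
I(R,s)=\int_M\chi(\varphi)\,dd^c|z|^2\wedge\omega^n.
\]

\smallskip
\emph{Step 5: for fixed large $R$, we have $I(R,s)\to0$ as $s\to0$.}
Choose a Hermitian metric on $\cO_Y(P)$, with Chern form $\alpha_P$, and let $s_P$ be the canonical section. For $\delta>0$ put
\[
\varphi_\delta=\varphi+\log\frac{|s_P|^2}{|s_P|^2+\delta},\qquad\alpha_\delta=\alpha_P+dd^c\log(|s_P|^2+\delta),\qquad e_\delta=\frac{\delta}{|s_P|^2+\delta}.
\]
The function $e^{\varphi_\delta}$ is smooth on $M$, and hence so is $\chi(\varphi_\delta)$. We have $\alpha_\delta\geq e_\delta\alpha_P$, so there is a constant $c_1$ with $\alpha_\delta^+:=\alpha_\delta+c_1e_\delta\omega_Y\geq0$ for all $\delta$. As $\delta\to0$, these positive forms converge to the current $[P]$, and therefore do so against continuous test forms. Where $\varphi$ is smooth we have $dd^c\varphi_\delta=dd^c\varphi-\alpha_\delta$. By \eqref{eq:subh} and continuity,
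\[
dd^c\chi(\varphi_\delta)\wedge\omega^n\geq-\alpha_\delta^+\wedge\omega^n\qquad\text{on }M.
\]
Put $\tau=R^2-|z|^2$, which is nonnegative on $M$ and zero on $\partial M$. Stokes' theorem gives
\[
\int_M\chi(\varphi_\delta)\,dd^c|z|^2\wedge\omega^n=\int_{\partial M}\chi(\varphi_\delta)\,d^c|z|^2\wedge\omega^n-\int_M\tau\,dd^c\chi(\varphi_\delta)\wedge\omega^n.
\]
The form $\tau\omega^n$ extends continuously by zero to $Y$, and $\varphi_\delta$ increases to $\varphi$. Letting $\delta\to0$, we obtain
\begin{equation}\label{eq:green}
I(R,s)\leq\int_{\partial M}\chi(\varphi)\,d^c|z|^2\wedge\omega^n+\int_{P\cap M}\tau\,\omega^n.
\end{equation}

The tensor field $\Xi$ is tangent to the fibres of $f$, and $d^c|z|^2$ is pulled back from $C$. So the first integral involves only the restriction of $\omega$ to the fibres in $\partial M$. On these fibres $u=w=0$ and $\omega=\omega_s$. The first integral is therefore
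\[
\int_{\partial M}\chi\bigl(\log|z^k\Xi|^2_{\omega_s}-b'\rho-c_0\bigr)\,d^c|z|^2\wedge\omega_s^n.
\]
Its integrand has at most logarithmic poles when $s=1$, and by \eqref{eq:small} it decreases to zero almost everywhere as $s\to0$. So this integral tends to zero.

For the second integral, write $\omega^n-\omega_s^n=dd^cu\wedge\Upsilon$, where $\Upsilon=\sum_{i=0}^{n-1}\omega^i\wedge\omega_s^{n-1-i}$ is closed and positive. We integrate by parts on resolutions of the components of $P$, on which $\{|z|=R\}$ is smooth for large $R$. Since $\tau=u=0$ on $\partial M$ and $u\geq0$, we find
\[
\int_{P\cap M}\tau\,\omega^n=\int_{P\cap M}\tau\,\omega_s^n-\int_{P\cap M}u\,dd^c|z|^2\wedge\Upsilon\leq\int_{P\cap M}\tau\,\omega_s^n.
\]
The right side tends to $\int_{P\cap M}\tau\,\omega_0^n$. This is zero, because the image of $P$ in $W$ has dimension less than $n$. Step 5 now follows from \eqref{eq:green}.

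\smallskip
\emph{Step 6: for fixed large $R$, we have $\liminf_{s\to0}I(R,s)>0$.}
We need two bounds on $u$. The function $e^{-b\rho}\sum|z\phi_i|^2$ is bounded. So, for a constant $c_2$ independent of $R$, the function
\[
v=\tfrac1b\log\Bigl(R^2e^{-b\rho}\sum|\phi_i|^2\Bigr)-c_2
\]
satisfies the hypotheses of Lemma~\ref{lem:metric}(1). The $\phi_i$ have no common zero on the compact set $\overline{\mathbb D}\times\partial U$, which is disjoint from $\Gamma$ and $F$. Hence
\begin{equation}\label{eq:lower}
u\geq\tfrac1b\log R-O(1)\qquad\text{over }\overline{\mathbb D}\times\partial U.
\end{equation}
Next, with $h_c$ as in \eqref{eq:tube}, the function $(u+\rho)\circ h_c$ is at most $1$ on $\partial\Gamma'_R$, and its $dd^c$ is at least $-s\,h_c^*\omega_Y$. By the maximum principle, once $s$ is small in terms of $R$ we have
\begin{equation}\label{eq:upper}
u\circ h_c\leq2\qquad\text{for all }|c|\leq R^{-\kappa}.
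\end{equation}

Use $(f,y)$ as coordinates near $x_0'$. Fix a general unit vector $\mathbf e\in\mathbb C^n$, and let $\zeta_R$ be the point with coordinates $(t_0,\frac12R^{-\kappa}\mathbf e)$. For large $R$ it lies in $\mathbb D\times U^*$, and by the choice of $\kappa'$ and $\eta$ we have $G(\zeta_R)\leq\kappa'\log R+O(1)$. On $\mathbb D\times U^*$ put
\[
\xi=u-\psi+\frac{G}{2b\kappa'}.
\]
By \eqref{eq:upper}, there are a number $T=\frac1{2b}\log R+O(1)$ and a neighbourhood $\mathbb D_R\times U_R$ of $\zeta_R$, both independent of $s$, such that $\xi<T$ on $\mathbb D_R\times U_R$ for all small $s$.

Let $t\in\mathbb D_R$. Since $u\geq0$, the function $\xi$ tends to infinity along $\{gg'=0\}$. By \eqref{eq:lower}, it exceeds $T+2$ near $\partial U$ when $R$ is large. Hence $\{\xi\leq T+1\}$ meets $\{t\}\times U^*$ in a compact set, and we may apply Lemma~\ref{lem:contact} on $(Y_t,\omega_s)$. On this fibre
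\[
\omega_s+dd^c\xi=\omega-dd^c\psi\leq\omega.
\]
We obtain a set $S_t\subset\{t\}\times U^*$, on which $\xi<T$ and $\omega|_{Y_t}\geq dd^c\psi$, such that
\[
\int_{S_t}\omega^n\geq\int_{\{t\}\times U_R}\omega_0^n.
\]
As $u$ and $G$ are nonnegative, the inequality $\xi<T$ implies
\[
b'u\leq\tfrac12(k+m)\log R+O(1),\qquad G\leq\kappa'\log R+O(1).
\]
Together with \eqref{eq:test}, \eqref{eq:k} and $w\geq-1$, this shows that on $S_t$
\[
\varphi\geq\bigl(2k-\kappa'-\tfrac12(k+m)\bigr)\log R-O(1)\geq\log R-O(1).
\]
Fix $R$ so large that the right side is at least $1$. Then for all small $s$,
\[
I(R,s)\geq\chi(1)\int_{\mathbb D_R\times U_R}dd^c|z|^2\wedge\omega_0^n.
\]
The right side does not depend on $s$, and it is positive because $p$ is an embedding on $W^\circ\setminus\Gamma$. This contradicts Step 5.
\end{proof}

\section{Rational curves in exposed rays}

To apply Proposition~\ref{prop:semipos} we need a supply of contractible sections. The next lemma says that a section is contractible if it is negative inside a base locus.

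\begin{lemma}\label{lem:contract}
Let $f\colon\cX\to C$ be a morphism from a normal projective variety to a smooth curve, and let $\Gamma$ be a section, with generic point $\xi$. Let $B$ be a Cartier divisor with $B\cdot\Gamma<0$, and let $\mathfrak b\neq0$ be an ideal such that $\mathfrak b\otimes\cO(B)$ is globally generated. Let $\cV\supsetneq\Gamma$ be a subvariety which is regular at $\xi$ and whose ideal $\mathcal I$ agrees with $\sqrt{\mathfrak b}$ at $\xi$. Suppose that the normalization $\cV^\nu$ is smooth along the lift $\Gamma^\nu$ of $\Gamma$, and that $\Gamma^\nu$ has ample conormal bundle in $\cV^\nu$. Then $\Gamma$ is contractible in $\cX$.
\end{lemma}

\begin{proof}
Let $\mathfrak f$ be the conductor of $\cV^\nu\to\cV$, and let $\mathfrak i$ be the ideal of $\Gamma^\nu$ in $\cV^\nu$. For large $l$, the bundle $\mathcal E=(\mathfrak f\,\mathfrak i^l)|_{\Gamma^\nu}/\text{torsion}$ is ample, since it is a quotient of $\mathfrak f|_{\Gamma^\nu}\otimes\operatorname{Sym}^l(\mathfrak i/\mathfrak i^2)$. The sheaf $\mathfrak f\,\mathfrak i^l$ is also an ideal of $\cO_{\cV}$. Let $\mathfrak c\supset\mathcal I$ be its preimage in $\cO_{\cX}$. Choose $e\geq1$ with $\mathcal I^e\subset\mathfrak b$ at $\xi$, and put $\mathfrak a_0=\mathfrak b+\mathfrak c^{e+1}$. This ideal is primary to the maximal ideal at $\xi$. Let $\mathfrak a\supset\mathfrak a_0$ be its primary component along $\Gamma$, and let $E$ be the divisor defined by $\mathfrak a$ on its normalized blow-up.

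Let $F$ be the class of a fibre of $f$, and put $\delta=\min\{1,\mu_{\min}(\mathcal E)\}>0$. We will show that $-E-\delta F$ is nef on $E$. Since $-E|_E$ is ample over $C$, this implies that $-E|_E$ is ample, and Theorem~\ref{thm:grauert} applies.

Only curves in $E$ which dominate $\Gamma$ need to be considered. Pass to a higher model on which $\mathfrak a,\mathfrak a_0,\mathfrak b,\mathfrak c,\mathcal I$ generate invertible ideals $\mathfrak a',\mathfrak a_0',\mathfrak b',\mathfrak c',\mathcal I'$. Let $\Sigma$ be the normalization of a curve on this model which maps onto $\Gamma$, and let $\zeta$ be its generic point. An inclusion of invertible ideals which is an equality at $\zeta$ gives an inequality between their degrees on $\Sigma$. In particular $\deg_\Sigma\mathfrak a'\geq\deg_\Sigma\mathfrak a_0'$. So it suffices to prove that $\deg_\Sigma\mathfrak a'_0\geq\delta F\cdot\Sigma$.

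At $\zeta$, the principal ideal $\mathfrak a_0'$ equals $\mathfrak b'$ or $\mathfrak c'^{e+1}$. In the first case, global generation gives
\[
\deg_\Sigma\mathfrak a_0'\geq\deg_\Sigma\mathfrak b'\geq-B\cdot\Sigma\geq F\cdot\Sigma.
\]
In the second case $\mathcal I'^e\subset\mathfrak c'^{e+1}$ at $\zeta$, so the inclusion $\mathcal I'\subset\mathfrak c'$ is strict at $\zeta$. Hence the surjection $\mathfrak c\otimes\cO_\Sigma\to\mathfrak c'|_\Sigma$ factors through $(\mathfrak c/\mathcal I)\otimes\cO_\Sigma$. The latter sheaf surjects onto the pullback of $\mathcal E$ with torsion kernel, because $\cV^\nu\to\cV$ is an isomorphism over $\xi$. Thus $\mathfrak c'|_\Sigma$ is a quotient of the pullback of $\mathcal E$, and
\[
\deg_\Sigma\mathfrak a_0'\geq(e+1)\deg_\Sigma\mathfrak c'\geq\mu_{\min}(\mathcal E)\,F\cdot\Sigma.\qedhere
\]
\end{proof}

Let $\mathcal T$ be a vector bundle of rank $e$ on a smooth projective curve, with Harder--Narasimhan slopes $\mu_1\geq\dots\geq\mu_e$ repeated according to rank. For $r\geq0$ put
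\[
S_r(\mathcal T)=\sum_{l\leq\min\{r,e\}}\max\{\mu_l,0\}.
\]
The following inequality takes the place of adjunction.

\begin{proposition}\label{prop:slope}
Let $V\not\subset\Nlc$ be a subvariety of $X$ of positive dimension. Assume that either $V=X$, or $V$ is an irreducible component of $\Bs|B|$ for a Cartier divisor $B$ with $|B|\neq\emptyset$. Let $C$ be a general complete intersection curve on the normalization $V^\nu$. If $V\neq X$, assume that $B\cdot C<0$. Then
\[
-L\cdot C\leq\sum_{i=1}^aS_{r_i}(T_{V^\nu}|_C).
\]
\end{proposition}

\begin{proof}
Put $\mathcal T=T_{V^\nu}|_C$, with slopes $\mu_1\geq\dots\geq\mu_e$. If $V=X$, then $\theta$ gives a nonzero map $\cO_C(-L)\to\bigotimes_i\bigwedge^{r_i}\mathcal T$. The maximal slope of the target is $\sum_i(\mu_1+\dots+\mu_{r_i})$, and the inequality follows.

Suppose that $V\neq X$. Replacing $C$ by a finite cover multiplies both sides of the inequality by the degree of the cover. So we may assume that the $\mu_l$ are integers, and it suffices to prove, for every such cover, that
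\begin{equation}\label{eq:rounded}
-L\cdot C\leq\sum_iS_{r_i}(\mathcal T)+m.
\end{equation}
Write $\gamma\colon C\to X$ for the induced map. Its image meets the open set $V^\circ$ of smooth points of $V$ which lie neither in $\Nlc$ nor in another component of $\Bs|B|$.

Put $n_l=\max\{\mu_l,0\}+1$. For $1\leq h\leq n_1$, let $j_h$ be the number of indices $l$ with $n_l\geq h$. This is the rank of a step $\mathcal T_h$ of the Harder--Narasimhan filtration. Choose distinct points $t_h\in\gamma^{-1}(V^\circ)$. For each $h$, choose germs $x_1,\dots,x_{j_h}$ of regular functions on $X$, vanishing at $\gamma(t_h)$, whose differentials restrict to a basis of the dual of the fibre of $\mathcal T_h$ at $t_h$. Let $t$ denote a local parameter at $t_h$. Choose an ideal on $C\times X$ which is cosupported in the fibres over the $t_h$ and equals $(t,x_1,\dots,x_{j_h})$ near each $(t_h,\gamma(t_h))$. Let $\cX$ be its normalized blow-up, and let $\Gamma\subset\cV\subset\cX$ be the strict transforms of the graph of $\gamma$ and of $C\times V$. Over $t_h$, the curve $\Gamma$ lies in the chart on which the functions $x_l/t$ are regular.

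We first check that $\Gamma$ is contractible. Near $\Gamma^\nu$, the variety $\cV^\nu$ is the blow-up of the smooth locus of $C\times V^\nu$ along smooth centres. So it is smooth there, and the normal bundle of $\Gamma^\nu$ is
\[
\mathcal N=\ker\Bigl(\mathcal T\longrightarrow\bigoplus_h\mathbb C^{j_h}\Bigr),
\]
where the $h$th component evaluates $dx_1,\dots,dx_{j_h}$ at $t_h$. Intersect the Harder--Narasimhan filtration of $\mathcal T$ with $\mathcal N$. At $t_h$ this twists the graded pieces of $\mathcal T_h$ by $\cO(-t_h)$ and leaves the other graded pieces unchanged. So $\mathcal N$ is an iterated extension of semistable bundles of slopes $\mu_l-n_l<0$, and its dual is ample. Lemma~\ref{lem:contract}, applied to the pullbacks of $B$ and of its base ideal, shows that $\Gamma$ is contractible.

Next we bound the poles of $\theta$. Let $E$ be a component of the fibre over $t_h$ in the above chart. The map $E\to X\times\mathbb A^{j_h}$ given by the $x_l/t$ is generically finite onto its image, and $d\log t$ has nonzero residue along $E$. Hence, at the generic point of $E$, the module $\Omega^1_{\cX}(\log E)$ is generated by $d\log t$, the differentials of regular functions on $X$, and the forms
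\[
\frac{dx_l}{t}=d\Bigl(\frac{x_l}{t}\Bigr)+\frac{x_l}{t}\,d\log t\qquad(1\leq l\leq j_h).
\]
Now $\theta$ vanishes when any of its arguments is $d\log t$. Since it is alternating in its $i$th block of arguments, a nonzero value involves at most $\min\{j_h,r_i\}$ of the forms $dx_l/t$ in that block. Therefore, near $\Gamma$, the tensor field $\theta$ is regular with values in $q^*L+f^*Q$, where
\[
Q=\sum_h\sum_i\min\{j_h,r_i\}\,t_h,\qquad\deg Q=\sum_i\sum_{l\leq\min\{r_i,e\}}n_l\leq\sum_iS_{r_i}(\mathcal T)+m.
\]
Proposition~\ref{prop:semipos} gives $L\cdot C+\deg Q\geq0$, which proves \eqref{eq:rounded}.
\end{proof}

Recall that a ray $R\subset\NE(X)$ is \emph{exposed} if $R=N^\perp\cap\NE(X)$ for a nef $\mathbb R$-Cartier divisor $N$.

\begin{proposition}\label{prop:ray}
Let $R$ be an $L$-negative exposed ray which is not contained in $\NE(X)_{-\infty}$. Then $R$ contains the class of a rational curve $\Sigma$ with $-L\cdot\Sigma\leq\ell$.
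\end{proposition}

\begin{proof}
Let $N$ expose $R$. After replacing $N$ by a large multiple, $A=N-L$ is ample by Kleiman's criterion. Let $\mathbf z\in R$ satisfy $A\cdot\mathbf z=1$, so that $-L\cdot\mathbf z=1$.

If $N$ is not big, put $V=X$. If $N$ is big, Theorem~\ref{thm:null} gives a Cartier divisor $B$, which is a multiple of $N-A'$ with $A'$ ample, such that $\Bs|B|=\mathbf B_+(N)$. We have $B\cdot\mathbf z<0$, so this locus is nonempty. Let $V$ be one of its components, and put $e=\dim V$. A general point of $V$ lies on a subvariety $Z\subset V$ of positive dimension with $N^{\dim Z}\cdot Z=0$. So $e\geq1$, and Theorem~\ref{thm:null}, applied to $V$, shows that $N|_V$ is not big. Thus $N^e\cdot V=0$ in both cases, with $e=n$ in the first.

Let $e'<e$ be maximal with $N^{e'}\cdot A^{e-e'}\cdot V>0$. As $\delta\to0$, the class $(N+\delta A)^{e-1}\cdot V$ has $N$-degree $O(\delta^{e-e'})$, while its $A$-degree is at least a positive multiple of $\delta^{e-e'-1}$. Perturbing $N+\delta A$ to a rational class, we obtain general complete intersection curves $C_j\subset V^\nu$ with $N\cdot C_j/A\cdot C_j\to0$. Since $N$ exposes $R$, the classes $[C_j]/(A\cdot C_j)$ converge to $\mathbf z$ in $N_1(X)$. In particular $V\not\subset\Nlc$, and Proposition~\ref{prop:slope} applies to $C=C_j$ for large $j$.

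For an ample $\mathbb R$-divisor $D$ on $X$, let $\lambda(D)\in(0,\infty]$ be the infimum of the $D$-degrees of the rational curves in $X$. Only finitely many numerical classes of curves have degree below a given bound, so this infimum is attained if it is finite. Suppose first that $D$ is a $\mathbb Q$-divisor. We claim that
\begin{equation}\label{eq:Sr}
S_r(T_{V^\nu}|_C)\leq(r+1)\frac{D\cdot C}{\lambda(D)}\qquad\text{for all }r\geq0.
\end{equation}
Let $\mathcal F$ be a step of the Harder--Narasimhan filtration of $T_{V^\nu}$ with $\mu_{\min}(\mathcal F)>0$. Then $2\mu_{\min}(\mathcal F)>\mu_{\max}(T_{V^\nu}/\mathcal F)$, so $\mathcal F$ is closed under the Lie bracket, as observed by Miyaoka \cite{Miy87}. If $r$ is its rank, then $S_r=-K_{\mathcal F}\cdot C$, and Theorem~\ref{thm:bb} gives \eqref{eq:Sr}. The inequality also holds for $r=0$. The function $S_r$ is affine between consecutive ranks of this kind and constant after the last one, so the claim follows.

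Combining \eqref{eq:Sr} with Proposition~\ref{prop:slope} gives $-L\cdot C_j\leq\ell\,(D\cdot C_j)/\lambda(D)$. Dividing by $A\cdot C_j$ and passing to the limit, we get
\[
\lambda(D)\leq\ell\,D\cdot\mathbf z.
\]
This extends to ample $\mathbb R$-divisors $D$, by approximating with rational $D'$ such that $D'-D$ is ample. Take $D=A+bN$ with $b>0$. We obtain a rational curve $\Sigma$ with
\[
A\cdot\Sigma+b\,N\cdot\Sigma\leq\ell.
\]
There are only finitely many classes of curves with $A\cdot\Sigma\leq\ell$, so $N\cdot\Sigma=0$ when $b$ is large. Then $[\Sigma]\in R$ and $-L\cdot\Sigma=A\cdot\Sigma\leq\ell$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
What remains is convex geometry. We arrange it as in \cite[\S4]{Wal26}, with one extra step to pass from exposed rays to extremal rays.

Let $A$ be an ample $\mathbb Q$-divisor. By Proposition~\ref{prop:ray}, every $(L+A)$-negative exposed ray outside $\NE(X)_{-\infty}$ contains a curve $\Sigma$ with
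\[
A\cdot\Sigma<-L\cdot\Sigma\leq\ell.
\]
So there are only finitely many such rays.

Now let $R$ be any $L$-negative extremal ray outside $\NE(X)_{-\infty}$, and choose $A$ so small that $R$ is $(L+A)$-negative. By Straszewicz's theorem \cite[Theorem 18.6]{Roc70}, applied to a compact slice of $\NE(X)$, the ray $R$ is a limit of exposed rays. These are eventually $(L+A)$-negative and outside the closed cone $\NE(X)_{-\infty}$, so they belong to a finite set. Hence $R$ is itself exposed. This proves (2) and (3). Countability follows by letting $A$ run through the fractions $\frac1jH$ of a fixed ample divisor $H$.

Finally, $\NE(X)$ is a closed convex cone containing no line, so each of its elements is a finite sum of elements of extremal rays \cite[Theorem 18.5]{Roc70}. Each extremal ray is $L$-nonnegative, or lies in $\NE(X)_{-\infty}$, or is one of the $R_j$. This proves (1).
\end{proof}

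\begin{proof}[Proof of Corollary~\ref{cor:dist}]
Apply Theorem~\ref{thm:main} to a nonzero rational section of $\det\mathcal D$. It has type $(r)$, so $\ell=r+1$. The last assertion follows because $H\cdot C_j\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quot}]
We may assume that $m'=m\operatorname{rank}\mathcal Q$ is positive. The surjection $(\Omega_X^1)^{\otimes m'}\to\det\mathcal Q$ defines a tensor field $\theta$ of type $(1,\dots,1)$ with $\cO_X(K_\theta)\simeq\det\mathcal Q$. Near any point, if $s_L$ is a local equation of $K_\theta$, then $s_L\theta$ takes a unit value on some tuple of regular $1$-forms. These forms lie in $\Omega^1_Y(\log E)$ for every divisor $E\subset Y$ over this neighbourhood, so $\ld(E)\geq0$. Thus $(\theta,0)$ is log canonical, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
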